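# The critical $L^p$ exponent of $\mathrm{Sp}(n,1)$ and $F_{4(-20)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be $F_{4(-20)}$ or $\mathrm{Sp}(n,1)$ with $n\ge2$, and let $Q=22$, respectively $4n+2$, be the conformal dimension of its boundary. It is known that $G$ acts properly by affine isometries on $L^p$ for $p>Q$, and that all such actions have fixed points for $p<2+\varepsilon$. For $F_{4(-20)}$ and for $2\le n\le7$ we close this gap: $G$ and its lattices have the fixed point property on $L^p$ if and only if $p<Q$. For every $n\geq 8$ we prove the fixed point property for $p\le0.96\,Q$. We also show that the equivariant $L^p$-compression of a noncompact Kazhdan group is at most $1/p$, which answers a question of Naor and Peres negatively.

## 1. Introduction

Groups are locally compact and second countable, and actions are continuous. An $L^p$-space is a real space $L^p(\Omega,\nu)$, with $1\le p<\infty$ and $(\Omega,\nu)$ standard and $\sigma$-finite. An affine isometric action is written $g\cdot f=\pi(g)f+b(g)$, and $b$ is its cocycle.

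A group $\Lambda$ has *property $FL^p$* if every such action on an $L^p$-space has a fixed point. This is equivalent to all cocycles being bounded [BFGM, BGM]. If $\Lambda$ has Kazhdan's property (T), put
$$p(\Lambda)=\sup\{p:\Lambda\text{ has }FL^p\}.$$
Marrakchi and de la Salle [MS] proved that $FL^p$ then holds for all $p<p(\Lambda)$. The problem of computing $p(\Lambda)$ goes back to Gromov [Gr, §6.D$_3$]; see [MS, §1].

Throughout, $G$ is a rank one simple Lie group with property (T) from the following table.

| $G$ | $k$ | $m$ | $Q=m+2k$ |
|---|---|---|---|
| $\mathrm{Sp}(n,1)$, $n\ge2$ | $3$ | $4n-4$ | $4n+2$ |
| $F_{4(-20)}$ | $7$ | $8$ | $22$ |

### What was known

Pansu [Pa1] showed that $G$ acts on $L^p(G)$ without fixed points for $p>Q$, and that this range is sharp for the regular representation. Cornulier, Tessera and Valette [CTV] showed that these actions are proper. Following [BP, Yu], Bourdon [Bo2] proved that a hyperbolic group acts properly on $\ell^p$ when $p$ exceeds the Ahlfors regular conformal dimension of its boundary. Cave and Dreesen [CD] extended this to actions of locally compact hyperbolic groups on $L^p$, with $\|b(g)\|\gtrsim|g|^{1/p}$.

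In the other direction, an argument of Fisher and Margulis gives $p(\Lambda)>2$ for every Kazhdan group [BFGM]. Simple Lie groups of higher rank have $p(\Lambda)=\infty$ [BFGM]; see [BBBS] for higher cohomological degrees. Large lower bounds are known for random groups [DM, LS, Op]. For the groups $G$ above, the best bounds I know of are those recorded in [MS]:
$$2<p(G)\le Q.$$
These bounds leave open even whether $p(\mathrm{Sp}(n,1))$ tends to infinity.

### Results

**Theorem A.** *Let $\Lambda$ be $G$ or a lattice in $G$.*

1. *If $G=F_{4(-20)}$, or $G=\mathrm{Sp}(n,1)$ with $2\le n\le7$, then $\Lambda$ has $FL^p$ if and only if $p<Q$.*
2. *If $G=\mathrm{Sp}(n,1)$ with $n\ge8$, then $\Lambda$ has $FL^p$ for all*
$$p<p_n:=\frac{22n-4+4\sqrt{10(n-1)(n+8)}}{9}.$$
*One has $p_n>3.84\,n+2>0.96\,Q$.*
3. *In all cases $\Lambda$ acts properly on an $L^p$-space for every $p\ge Q$.*

Parts 1 and 2 are the main new results. Part 3 is known for $p>Q$, and we give an explicit action at $p=Q$. I know of no earlier group whose exponent $p(\Lambda)$ has been computed and lies in $(2,\infty)$.

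The exact exponent for $n\ge8$ is **not** determined here. For example, the theorem gives $33.98<p(\mathrm{Sp}(8,1))\le34$. Remark 3.4 explains where the restriction comes from.

At $p=Q$, fixed points persist if the linear part preserves a measure.

**Theorem B.** *Let $G$ be as in Theorem A(1), and let $\Gamma<G$ be a cocompact lattice. Then $H^1(\Gamma,L^Q(\Omega,\nu))=0$ for every measure-preserving action of $\Gamma$ on $(\Omega,\nu)$. The group $\Gamma$ has the fixed point property for affine isometric actions on $\ell^p$ if and only if $p\le Q$.*

**Corollary C.** *Suppose that a lattice in $G$ has a homomorphism with infinite image to a word-hyperbolic group $\Gamma'$. Then the Ahlfors regular conformal dimension of $\partial\Gamma'$ is at least $Q$ in case (1) of Theorem A, and at least $p_n$ in case (2).*

Thus, in case (1), a cocompact lattice has the smallest conformal dimension among all its infinite hyperbolic quotients.

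The *equivariant compression* $\alpha_p^\#(\Lambda)$ is the supremum of the $a\in[0,1]$ for which some $L^p$-cocycle satisfies $\|b(g)\|\ge c|g|^a-C$ with $c>0$. Here $|g|$ is the word length for a compact generating set.

**Theorem D.**

1. *Every noncompact group $\Lambda$ with property (T) satisfies $\alpha^\#_p(\Lambda)\le1/p$.*
2. *The cocycle of every fixed-point-free affine isometric action of $G$ on an $L^p$-space satisfies $\|b(g)\|\asymp|g|^{1/p}$ as $g\to\infty$.*

So the lower bound $1/p$ of [Yu, Bo2, CD] is the exact compression for hyperbolic groups with property (T), whenever $p$ exceeds the conformal dimension. Naor and Peres [NP] asked whether every hyperbolic group has $\alpha_p^\#\ge1/2$ for some $p$. Every infinite hyperbolic Kazhdan group is a counterexample, since its compression is $0$ for $p\le2$. For the seven groups in Theorem A(1), we obtain
$$\alpha_p^\#(G)=0\quad(p<Q),\qquad \alpha_p^\#(G)=1/p\quad(p\ge Q).$$

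### Method

We represent an $L^p$-cocycle by an equivariant family of $(p-2)$-harmonic functions on the symmetric space. We then integrate a combination of three divergence identities.

The first two are weighted forms of Bochner's formula and of the Matsushima–Corlette formula [Ma, Co]. The third uses the quaternionic or octonionic line through the gradient, and is what makes a sharp inequality possible. Discrete $p$-Laplacians have been used for fixed point theorems in [Bo1, DM].

We use two theorems of Marrakchi and de la Salle, numbered as in the arXiv version of [MS].

* **(MS1)** [MS, Theorem 4.3]. Let $b$ be the cocycle of an affine isometric action of $\Lambda$ on an $L^r$-space, and let $p>r$. There are a measure-preserving action of $\Lambda$ on some $(\Omega,\nu)$ and a cocycle $b'$ for the associated representation on $L^p(\Omega,\nu)$ with $\|b'(g)\|_p^p=\|b(g)\|_r^r$ for all $g$.
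* **(MS2)** [MS, Theorem 5]. For every lattice $\Lambda<G$ one has $p(\Lambda)=p(G)$. We need this only for noncocompact lattices.

The letters $c,C$ denote positive constants that may change from line to line.

## 2. Two consequences of property (T)

Let $\Lambda$ have property (T). It is compactly generated and unimodular. Let $\mu_0$ be normalized Haar measure on a compact symmetric generating neighbourhood $S$ of the identity, and put $\mu=\mu_0*\mu_0$. There is $\kappa\in(0,1)$ such that $\|\sigma(\mu)\|\le\kappa$ for every orthogonal representation $\sigma$ without nonzero invariant vectors. Also, every affine isometric action of $\Lambda$ on a Hilbert space has a fixed point. For these facts, and for property (T) of $G$ and its lattices, see [BHV].

Let $p>2$. By the Banach–Lamperti theorem, an isometric representation on $L^p(\Omega,\nu)$ has the form
$$\pi(g)f=\varepsilon_g\cdot(dg_*\nu/d\nu)^{1/p}\,f\circ g^{-1}$$
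for a nonsingular action on $\Omega$ and functions $\varepsilon_g$ with values $\pm1$. Let $\lambda$ be the Koopman representation of this action on $L^2(\Omega,\nu)$, without signs. Then
$$|\pi(g)f|^{p/2}=\lambda(g)|f|^{p/2}.\tag{2.1}$$

The next two lemmas are essentially known; compare [BFGM] and [MS, Theorem 3].

**Lemma 2.1.** *Given an affine isometric action on $L^p(\Omega)$, $p>2$, there is an invariant partition $\Omega=\Omega'\sqcup\Omega''$ such that the affine action on $L^p(\Omega')$ has a fixed point and $\lambda$ has no nonzero invariant vector in $L^2(\Omega'')$.*

*Proof.* Let $\Omega'$ be the essential union of the supports of the invariant finite measures that are absolutely continuous with respect to $\nu$. The assertion about $\Omega''$ follows.

If $\Omega'$ is not null, a countable sum gives an invariant probability measure equivalent to $\nu|_{\Omega'}$. After changing the density to this measure, $\pi$ is isometric on every $L^r(\Omega')$.

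Let $T=\pi(\mu)$, and let $E$ be the orthogonal projection onto the invariant vectors in $L^2(\Omega')$. Then $\|T^j-E\|_{2\to2}\le\kappa^j$. In particular $E$, like $T^j$, is a contraction of $L^\infty$. Interpolation gives $\|T^j-E\|_{p\to p}\le C\kappa^{2j/p}$.

Since $L^p(\Omega')\subset L^2(\Omega')$, we have $b(g)=h-\pi(g)h$ on $\Omega'$ for some $h\in L^2$ with $Eh=0$. The vector $\bar b=\int b\,d\mu=h-Th$ is in $L^p$. Hence so is $h=\sum_{j\ge0}(T^j-E)\bar b$. ∎

**Lemma 2.2.** *If $p>2$ and $\lambda$ has no nonzero invariant vector, then $\|\pi(\mu)\|_{p\to p}\le\kappa^{2/p}$.*

*Proof.* Take unit vectors $f\in L^p$ and $h\in L^{p'}$, and put $F=|f|^{p/2}$, $F'=|h|^{p'/2}$. By (2.1),
$$|\pi(g)f|\,|h|=\big((\lambda(g)F)F'\big)^{2/p}\,(F'^2)^{1-2/p}.$$
Hölder's inequality on $\mu\times\nu$ bounds the integral of this by $\langle\lambda(\mu)F,F'\rangle^{2/p}\le\kappa^{2/p}$. ∎

## 3. The pointwise inequality

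### 3.1. Linear algebra

Let $X=G/K$ be the symmetric space, with base point $o$ and sectional curvatures in $[-4,-1]$. A unit tangent vector $e$ lies in a unique quaternionic or octonionic line $L=L(e)$, of real dimension $k+1$. Write
$$T_xX=\mathbb Re\oplus V\oplus W,\qquad L=\mathbb Re\oplus V,\qquad \dim V=k,\quad\dim W=m,$$
with orthogonal summands. Let $P_L,P_V,P_W$ be the orthogonal projections. The Jacobi operator is
$$R(\cdot,e)e=-4P_V-P_W,\qquad\text{so that}\qquad\mathrm{Ric}=-(m+4k).\tag{3.1}$$

Give the symmetric endomorphisms of $T_xX$ the inner product $\operatorname{tr}(AB)$. On this space there is a $G$-invariant, hence parallel, orthogonal projection $\Pi$ with
$$\Pi(I)=I,\qquad(k+1)\,\Pi(e\otimes e)=P_{L(e)}\quad\text{for all unit vectors }e.\tag{3.2}$$
It is given as follows.

* In the quaternionic case, $\Pi(A)=\frac14\big(A+\sum_{i=1}^3J_iAJ_i^{-1}\big)$, where $J_1,J_2,J_3$ is a standard basis of the quaternionic structure.
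* In the octonionic case, the $\mathrm{Spin}(9)$-structure on $\mathbb R^{16}$ is spanned by nine anticommuting symmetric involutions $S_i$, and $P_{L(e)}=\frac12\big(I+\sum_i\langle S_ie,e\rangle S_i\big)$. We take for $\Pi$ the orthogonal projection onto the span of $I$ and the $S_i$. See [BG] for the curvature in this case.

Put $\Phi=(k+1)\Pi-\mathrm{id}$. This operator is self-adjoint and parallel, and
$$\Phi(e\otimes e)=P_V,\qquad\Phi(I)=kI,\qquad\Phi(P_L)=kP_L.\tag{3.3}$$

Fix $e$ and a symmetric endomorphism $H$. Define $\alpha,\beta\in\mathbb R$, $v\in V$ and $y,z\in W$ by
$$He=\alpha e+v+y,\qquad\beta=\langle H,P_V\rangle,\qquad P_W\Phi(H)e=-kz.$$
Define four remainders:
$$\begin{aligned}
r_1&=|P_VHP_V|^2-\beta^2/k,& r_2&=|P_WHP_V|^2-k|z|^2,\\
r_3&=|P_WHP_W|^2,& r_4&=(k+1)|\Pi H|^2-(\alpha+\beta)^2-2|y-kz|^2.
\end{aligned}$$

**Lemma 3.1.** *One has $\Phi(H)e=\beta e-v-kz$, and $r_1,r_2,r_3,r_4\ge0$.*

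*Proof.* For every unit vector $e'\in L$, (3.2) gives
$$(k+1)\langle\Pi(H)e',e'\rangle=\langle H,P_L\rangle=\alpha+\beta.$$
So the compression of $(k+1)\Pi(H)$ to $L$ is the scalar $\alpha+\beta$. This proves the formula for $\Phi(H)e$. Clearly $r_1,r_3\ge0$.

For $w\in W$, put $A_w=e\otimes w+w\otimes e$ and $B_w=(k+1)\Pi(A_w)$. By (3.2), $B_w$ is the derivative at $t=0$ of the projection $P_t$ onto the line through $e+tw$. Differentiating $P_t^2=P_t$ shows that $B_w$ maps $L$ into $W$ and $W$ into $L$. Differentiating $P_t(e+tw)=e+tw$ gives $B_we=w$. Hence
$$|B_w|^2=(k+1)\langle B_w,A_w\rangle=2(k+1)|w|^2.$$

It follows that $\Phi(A_w)=B_w-A_w$ kills $e$, has nonzero blocks only between $V$ and $W$, and has squared norm $2k|w|^2$. By self-adjointness,
$$\langle H,\Phi(A_w)\rangle=-2k\langle z,w\rangle,\qquad\langle H,B_w\rangle=2\langle y-kz,w\rangle.$$
The first equality with $w=z$ and the Cauchy–Schwarz inequality give $r_2\ge0$.

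Finally, $P_L$ and $B_{y-kz}$ are orthogonal vectors in the range of $\Pi$. Bessel's inequality for these two vectors gives $r_4\ge0$. ∎

From the definitions and the lemma,
$$\begin{aligned}
|H|^2&=\alpha^2+\beta^2/k+2|v|^2+2|y|^2+2k|z|^2+r_1+2r_2+r_3,\\
\langle\Phi H,H\rangle&=(\alpha+\beta)^2+2|y-kz|^2+r_4-|H|^2,\\
\langle P_V,H^2\rangle&=\beta^2/k+|v|^2+k|z|^2+r_1+r_2,\\
\langle\Phi(H)e,He\rangle&=\alpha\beta-|v|^2-k\langle y,z\rangle.
\end{aligned}\tag{3.4}$$

### 3.2. Three divergence identities

Let $u$ be a smooth function without critical points on an open subset of $X$. Put
$$\xi=\nabla u,\quad U=\nabla^2u,\quad\rho=|\xi|,\quad e=\xi/\rho,\quad H=U/\rho,\quad\tau=\operatorname{tr}H.$$
Then $\nabla\log\rho=He$. We apply the notation of §3.1 to $(e,H)$ and define three vector fields:
$$Y_0=He-\tau e,\qquad Y_1=\Phi(H)e,\qquad Y_2=\beta e-v.$$

**Lemma 3.2.**
$$\begin{aligned}
\rho^{-2}\operatorname{div}(\rho^2Y_0)&=|H|^2-\tau^2-(m+4k),\\
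\rho^{-2}\operatorname{div}(\rho^2Y_1)&=\langle\Phi H,H\rangle+k(m+4),\\
\rho^{-4}\operatorname{div}(\rho^4Y_2)&=3\langle\Phi(H)e,He\rangle+\beta\tau-\langle P_V,H^2\rangle+4k.
\end{aligned}$$

*Proof.* We use the Ricci identity $(\nabla_aU)a'-(\nabla_{a'}U)a=R(a,a')\xi$. Let $(e_i)$ be an orthonormal eigenbasis of $U$ at the point considered.

*First identity.* We have $\rho^2Y_0=U\xi-(\Delta u)\xi$, so this is Bochner's formula together with (3.1).

*Second identity.* We have
$$\operatorname{div}(\Phi(U)\xi)=\langle\Phi U,U\rangle+\sum_i\langle\Phi(\nabla_{e_i}U)e_i,\xi\rangle.$$
Totally symmetric 3-tensors are spanned by the tensors $a\otimes a\otimes a$, and $\Phi(a\otimes a)a=0$ by (3.3). So the total symmetrization of $\nabla U$ contributes nothing to the sum.

By the Ricci identity, the rest of $\nabla U$ is an invariant linear function of $\xi$. Since $K$ is transitive on the unit sphere, the sum equals $c_*|\xi|^2$ for a constant $c_*$ independent of $u$.

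To find $c_*$, take for $u$ a Busemann function. Then $\xi=e$ and $U=2P_V+P_W=I+P_L-2e\otimes e$. By (3.3),
$$\Phi(U)=2k\,e\otimes e+(2k-2)P_V+kP_W.$$
Thus $\operatorname{div}(\Phi(U)\xi)=2k(m+2k)$ and $\langle\Phi U,U\rangle=2k(2k-2)+km$. The difference is $c_*=k(m+4)$.

*Third identity.* Put $N=\Phi(\xi\otimes\xi)=\rho^2P_V$. Then
$$\rho^4Y_2=\langle N,U\rangle\xi-NU\xi,\qquad\nabla_aN=\Phi(Ua\otimes\xi+\xi\otimes Ua).$$
Polarizing $\Phi(a\otimes a)a=0$ gives $\Phi(a\otimes\xi+\xi\otimes a)a=-\Phi(a\otimes a)\xi$. Applying this to the eigenvectors $e_i$ gives $\sum_i(\nabla_{e_i}N)e_i=-\Phi(U)\xi$. The Ricci identity and (3.1) give
$$\sum_i\langle(\nabla_{e_i}U)\xi,Ne_i\rangle=\langle N,\nabla_\xi U\rangle-4k\rho^4.$$
Therefore
$$\begin{aligned}
\operatorname{div}(\langle N,U\rangle\xi)&=2\langle\Phi(U)\xi,U\xi\rangle+\langle N,\nabla_\xi U\rangle+\langle N,U\rangle\Delta u,\\
\operatorname{div}(NU\xi)&=-\langle\Phi(U)\xi,U\xi\rangle+\langle N,\nabla_\xi U\rangle-4k\rho^4+\langle N,U^2\rangle.
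\end{aligned}$$
Subtract and divide by $\rho^4$. ∎

Now let $p>4$, and suppose that $u$ is $(p-2)$-harmonic, meaning $\operatorname{div}(\rho^{p-4}\nabla u)=0$. Equivalently,
$$\tau=-(p-4)\alpha.\tag{3.5}$$
Put
$$D_i=\rho^{-p}\operatorname{div}(\rho^pY_i).$$
To obtain $D_i$ from Lemma 3.2, add $(p-2)\langle He,Y_i\rangle$ for $i=0,1$, and add $(p-4)\langle He,Y_2\rangle=(p-4)(\alpha\beta-|v|^2)$ for $i=2$. In particular,
$$\begin{aligned}
\langle He,Y_0\rangle&=|He|^2+(p-4)\alpha^2,\\
D_0&=|H|^2+(p-2)|He|^2+2(p-4)\alpha^2-(m+4k).
\end{aligned}\tag{3.6}$$
Substituting (3.4) and (3.5) gives
$$\begin{aligned}
D_0={}&3(p-3)\alpha^2+\tfrac1k\beta^2+p|y|^2+2k|z|^2\\&+p|v|^2+r_1+2r_2+r_3-(m+4k),\\[3pt]
D_1={}&p\alpha\beta+\tfrac{k-1}k\beta^2-k(p+2)\langle y,z\rangle+2k(k-1)|z|^2\\&-p|v|^2-r_1-2r_2-r_3+r_4+k(m+4),\\[3pt]
D_2={}&3\alpha\beta-\tfrac1k\beta^2-3k\langle y,z\rangle-k|z|^2\\&-p|v|^2-r_1-r_2+4k.
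\end{aligned}\tag{3.7}$$

### 3.3. A nonnegative combination

Call $p$ *admissible* in either of the following cases:

* **(I)** $G=F_{4(-20)}$ or $G=\mathrm{Sp}(n,1)$ with $2\le n\le7$, and $p=Q$.
* **(II)** $G=\mathrm{Sp}(n,1)$ with $n\ge8$, and $3n\le p<p_n$.

**Proposition 3.3.** *Let $p$ be admissible. There are constants $a_0,a_1,a_2$ such that, for every $(p-2)$-harmonic function $u$ as above,*
$$a_0D_0+a_1D_1+a_2D_2\ge0.$$
*Wherever equality holds, $\alpha=\beta=r_1=r_2=0$, $v=0$ and $y=z$. In case (II), equality also forces $y=z=0$.*

*Proof.* By (3.7),
$$\begin{aligned}
\sum_i a_iD_i={}&\mathcal A+\mathcal B+\mathcal C+(a_0-a_1-a_2)(p|v|^2+r_1+r_2)\\&+(a_0-a_1)(r_2+r_3)+a_1r_4,
\end{aligned}$$
where
$$\begin{aligned}
\mathcal A&=3(p-3)a_0\,\alpha^2+(pa_1+3a_2)\,\alpha\beta+\tfrac1k\big(a_0+(k-1)a_1-a_2\big)\beta^2,\\
\mathcal B&=pa_0|y|^2-k\big((p+2)a_1+3a_2\big)\langle y,z\rangle+k\big(2a_0+2(k-1)a_1-a_2\big)|z|^2,\\
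\mathcal C&=-(m+4k)a_0+k(m+4)a_1+4ka_2.
\end{aligned}$$
Choose the coefficients as follows.

| Case | $a_0$ | $a_1$ | $a_2$ | $a_0-a_1$ | $a_0-a_1-a_2$ |
|---|---|---|---|---|---|
| $F_{4(-20)}$ | $105$ | $17$ | $84$ | $88$ | $4$ |
| $2\le n\le7$ | $3n+12$ | $5n-2$ | $8+8n-4n^2$ | $14-2n$ | $2(n-1)(2n-3)$ |
| $n\ge8$ | $3$ | $3$ | $2-2n$ | $0$ | $2n-2$ |

In every row $\mathcal C=0$, $a_1>0$, $a_0-a_1\ge0$ and $a_0-a_1-a_2>0$. It remains to examine $\mathcal A$ and $\mathcal B$.

*The group $F_{4(-20)}$, $p=22$.* Here
$$\mathcal B=2310\,|y-z|^2,\qquad\mathcal A=5985\,\alpha^2+626\,\alpha\beta+\tfrac{123}7\beta^2.$$
The form $\mathcal A$ is positive definite, because $626^2=391876<420660=4\cdot5985\cdot\frac{123}7$.

*The case $2\le n\le7$, $p=4n+2$.* Here
$$\begin{aligned}
\mathcal B&=3(n+4)(4n+2)\,|y-z|^2,\\
\mathcal A&=9(n+4)(4n-1)\,\alpha^2+2(n+2)(4n+5)\,\alpha\beta+\tfrac13n(4n+5)\,\beta^2.
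\end{aligned}$$
The determinant of $\mathcal A$ is $4n+5$ times
$$3n(n+4)(4n-1)-(n+2)^2(4n+5)=8n^3-20+24n(n-2),$$
which is positive.

*The case $n\ge8$.* Here
$$\begin{aligned}
\mathcal B&=3p|y|^2-9(p-2n+4)\langle y,z\rangle+6(n+8)|z|^2,\\
\mathcal A&=9(p-3)\,\alpha^2+3(p-2n+2)\,\alpha\beta+\tfrac13(2n+7)\,\beta^2.
\end{aligned}$$
The form $\mathcal B$ is positive definite when
$$9(p-2n+4)^2-8(n+8)p<0.$$
This quadratic polynomial in $p$ is negative at $3n$, equals $4(n-7)^2$ at $4n+2$, and has larger root $p_n$. So $3n<p_n<4n+2$, and $\mathcal B$ is positive definite for admissible $p$.

For these $p$ we have $0<p-2n+2\le\min(p-3,\,2n+7)$. Hence $9(p-2n+2)^2<12(p-3)(2n+7)$, and $\mathcal A$ is positive definite too. ∎

**Remark 3.4.** This remark is not used in the proofs. Write $X=NA$ as in the Iwasawa decomposition, and let $u$ be a nonzero homomorphism $N\to\mathbb R$, extended constantly along the vertical geodesics. This function has $y=z$, and all three $D_i$ vanish for it at $p=Q$.

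A sharp combination must therefore have $\mathcal B$ proportional to $|y-z|^2$ and $\mathcal C=0$. These two conditions determine $(a_0:a_1:a_2)$. For $\mathrm{Sp}(n,1)$, the resulting coefficient of $r_3$ is $14-2n$, which is negative for $n\ge8$.

## 4. Nonlinear harmonic representatives

Fix a torsion-free cocompact lattice $\Gamma<G$, which exists by theorems of Borel and Selberg. Let $\Gamma$ act on $(\Omega,\nu)$ preserving $\nu$. In this section we assume that **$L^2(\Omega,\nu)$ has no nonzero invariant vector**. Fix $p>4$ and put $q=p-2$.

Let $\mathcal D\subset X$ be a relatively compact Borel fundamental domain. Choose $0\le\eta\in C_c^\infty(X)$ with $\sum_\gamma\eta\circ\gamma=1$. A *function on $Z$* will mean a measurable function on $X\times\Omega$ that is invariant under the diagonal action of $\Gamma$. We put
$$\int_Zf=\int_{\mathcal D\times\Omega}f=\int_{X\times\Omega}\eta f.$$
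For a bounded set $B\subset X$ one has $\int_{B\times\Omega}|f|\le C_B\int_Z|f|$. All derivatives are taken in the variable $x\in X$.

Let $W^{1,q}(Z)$ consist of the $f\in L^q(Z)$ such that $f(\cdot,\omega)\in W^{1,q}_{\rm loc}(X)$ for almost every $\omega$, and $|\nabla f|\in L^q(Z)$.

**Lemma 4.1.** *For $f\in W^{1,q}(Z)$, one has $\|f\|_q\le C\|\nabla f\|_q$.*

*Proof.* Let $\mu$ be the measure of §2 for $\Gamma$. Take a ball $B\supset\mathcal D$, and let $\bar f(\omega)$ be the mean of $f(\cdot,\omega)$ over $B$. Then $\bar f(\gamma^{-1}\omega)$ is its mean over $\gamma B$.

Apply the ordinary Poincaré inequality on a ball containing $\gamma B$ for all $\gamma\in\operatorname{supp}\mu$, and integrate over $\Omega$. This gives
$$\|f-\bar f\|_{L^q(\mathcal D\times\Omega)}+\max_{\gamma\in\operatorname{supp}\mu}\|\bar f-\bar f\circ\gamma^{-1}\|_{L^q(\Omega)}\le C\|\nabla f\|_q.$$
By Lemma 2.2, the second term is at least $(1-\kappa^{2/q})\|\bar f\|_q$. ∎

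Put $A(\xi)=|\xi|^{q-2}\xi$. A function $u\in W^{1,q}_{\rm loc}$ is $q$-harmonic if $\operatorname{div}A(\nabla u)=0$ weakly. We use the classical interior regularity theory [Se, DB, To]. A $q$-harmonic function on a ball $B(x,2)\subset X$ satisfies
$$\|u\|_{C^{1,\sigma}(B(x,1))}\le C\|u\|_{L^q(B(x,2))},\tag{4.1}$$
where $C$ and $\sigma>0$ depend only on $X$ and $q$. It is smooth where its gradient is nonzero.

**Proposition 4.2.** *Let $b:\Gamma\to L^p(\Omega)$ be a cocycle. There is a measurable function $u$ on $X\times\Omega$ such that:*

1. *$u(\cdot,\omega)$ is $q$-harmonic for almost every $\omega$;*
2. *$u(\gamma x,\gamma\omega)=u(x,\omega)+b(\gamma)(\gamma\omega)$;*
3. *$u$ and $|\nabla u|$ belong to $L^p(B\times\Omega)$ for every ball $B$.*

Since $q<p$ and $\nu$ is infinite, the $q$-energy need not be finite. We therefore use an approximation.

*Proof.* **Step 1: a smooth representative.** The function
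$$u_0(x,\omega)=\sum_\gamma\eta(\gamma^{-1}x)\,b(\gamma)(\omega)$$
satisfies (2). So $F=\nabla u_0$ is $\Gamma$-equivariant. On $\mathcal D\times\Omega$ we have $|F|+|\nabla F|\le M(\omega)$ for some $M\in L^p(\Omega)$. Hence $\theta=\operatorname{div}A(F)$ is a function on $Z$ with $|\theta|\le CM^{q-1}$ there. Thus
$$\theta\in L^s(Z),\qquad s=\frac p{p-3}.$$

Choose sets $\emptyset=E_0\subset E_1\subset\cdots$ of finite measure that exhaust $\Omega$, with $M$ bounded on each. Let $\theta_j$ be the function on $Z$ equal to $\theta$ on $\mathcal D\times E_j$ and to $0$ on the rest of $\mathcal D\times\Omega$. Then $\theta_j\to\theta$ in $L^s(Z)$. A ball $B$ meets only finitely many translates of $\mathcal D$. So for almost every $\omega$ and every $B$, we have $\theta_j(\cdot,\omega)=\theta(\cdot,\omega)$ on $B$ for all large $j$.

**Step 2: approximate solutions.** Let
$$\mathcal W=\{f\in W^{1,q}(Z):|F|^{(q-2)/2}|\nabla f|\in L^2(Z)\}.$$
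With its natural norm, this is a closed subspace of a product of $L^q$- and $L^2$-spaces, so it is reflexive. For $q\ge2$ one has the elementary estimates
$$\begin{gathered}
\Theta(F,\zeta):=\tfrac1q|F+\zeta|^q-\tfrac1q|F|^q-\langle A(F),\zeta\rangle\asymp|F|^{q-2}|\zeta|^2+|\zeta|^q,\\
|A(F+\zeta)-A(F)|\le C\big(|F|^{q-2}|\zeta|+|\zeta|^{q-1}\big),\\
\langle A(\zeta)-A(\zeta'),\zeta-\zeta'\rangle\ge c|\zeta-\zeta'|^q.
\end{gathered}\tag{4.2}$$
The functional $f\mapsto\int_Z\big(\Theta(F,\nabla f)-\theta_jf\big)$ is therefore convex and continuous on $\mathcal W$. It is coercive by Lemma 4.1. Let $f_j$ be a minimizer, with $f_0=0$. Differentiation under the integral, justified by (4.2), gives
$$\int_Z\langle A(F+\nabla f_j)-A(F),\nabla h\rangle=\int_Z\theta_jh\qquad(h\in\mathcal W).\tag{4.3}$$

The functions $h(x,\omega)=\sum_\gamma\varphi(\gamma x)1_E(\gamma\omega)$, with $\varphi\in C_c^\infty(X)$ and $\nu(E)<\infty$, belong to $\mathcal W$. Insert them in (4.3), unfold the sum, and let $\varphi$ run through a countable dense family. For almost every $\omega$ we obtain
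$$\operatorname{div}A\big(\nabla(u_0+f_j)\big)=\theta-\theta_j\quad\text{weakly on }X.\tag{4.4}$$

**Step 3: convergence in $L^p$.** Let $t$ be the truncation of $f_i-f_j$ to an interval $[-R,R]$. Then $t\in L^p(Z)$, $t^3\in\mathcal W$ and $|t|^{p/q}\in W^{1,q}(Z)$. Test the difference of the equations (4.3) for $i$ and $j$ against $t^3$. By (4.2) and Hölder's inequality,
$$c\int_Zt^2|\nabla t|^q\le\|\theta_i-\theta_j\|_s\,\|t\|_p^3.$$
Since $p-q=2$, Lemma 4.1 applied to $|t|^{p/q}$ gives $\|t\|_p^p\le C\int_Zt^2|\nabla t|^q$. Letting $R\to\infty$, we get
$$\|f_i-f_j\|_p^{p-3}\le C\|\theta_i-\theta_j\|_s.$$
As $f_0=0$, the $f_j$ belong to $L^p(Z)$ and converge there to some $f$.

**Step 4: the limit.** Put $u=u_0+f$. It satisfies (2), and $u\in L^p(B\times\Omega)$ for every ball $B$. Along a subsequence, $u_0+f_j\to u$ in $L^p_{\rm loc}(X)$ for almost every $\omega$. By (4.4), these functions are eventually $q$-harmonic on any given ball. By (4.1) they converge locally in $C^1$, so $u(\cdot,\omega)$ is $q$-harmonic.

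Finally, (4.1) and $q<p$ give $\sup_{B(x,1)}|\nabla u|^p\le C\int_{B(x,2)}|u|^p$. Integrating over $\Omega$ proves (3). ∎

## 5. The vanishing theorem

Let $u$ be given by Proposition 4.2. We use the notation of §3.2 on the set $\{\rho>0\}$, and set all integrands equal to zero where $\rho=0$. The functions $\rho$, $|H|$ and $D_i$ are functions on $Z$, the fields $Y_i$ are equivariant, and $\int_Z\rho^p<\infty$.

**Lemma 5.1.** *One has $\int_Z\rho^p|H|^2<\infty$. If $\phi$ is smooth on $(0,\infty)$, and $\phi(t)$ and $t\phi'(t)$ are bounded, then*
$$\int_Z\rho^p\Big(\phi(\rho)D_i+\rho\phi'(\rho)\langle He,Y_i\rangle\Big)=0\qquad(i=0,1,2).\tag{5.1}$$

*Proof.* Note that $|Y_i|\le C|H|$ and $|D_i|\le C(1+|H|^2)$. Let $\chi$ be smooth and nondecreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put $\chi_\epsilon(t)=\chi(t/\epsilon)$.

Fix $\omega$ and $\zeta\in C_c^\infty(X)$. The field $\zeta^2\chi_\epsilon(\rho)\rho^pY_0$ is smooth and compactly supported, so its divergence has integral zero. By (3.6), the term containing $\chi_\epsilon'$ is nonnegative, and $D_0\ge|H|^2-(m+4k)$. Therefore
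$$\int_X\zeta^2\chi_\epsilon(\rho)\rho^p|H|^2\le C\int_X\zeta^2\rho^p+C\int_X|\zeta|\,|\nabla\zeta|\,\chi_\epsilon(\rho)\rho^p|H|.$$
Absorb the last term by Young's inequality and let $\epsilon\to0$. This gives
$$\int_X\zeta^2\rho^p|H|^2\le C\int_X(\zeta^2+|\nabla\zeta|^2)\rho^p.$$
Taking $\zeta=1$ on $\mathcal D$ and integrating over $\Omega$ proves the first assertion.

Now put $Y=\chi_\epsilon(\rho)\phi(\rho)\rho^pY_i$. This field is equivariant and smooth in $x$. Both $|Y|$ and $\operatorname{div}Y$ are integrable on $Z$. Hence
$$\int_Z\operatorname{div}Y=-\int_{X\times\Omega}\langle\nabla\eta,Y\rangle=-\int_{\mathcal D\times\Omega}\Big\langle\nabla\sum_\gamma\eta\circ\gamma,\ Y\Big\rangle=0.$$
The term of $\operatorname{div}Y$ containing $\chi_\epsilon'$ is bounded by $C\rho^p|H|^21_{\{\epsilon\le\rho\le2\epsilon\}}$. Dominated convergence as $\epsilon\to0$ gives (5.1). ∎

**Theorem 5.2.** *Let $p$ be admissible, and let $\Gamma<G$ be a torsion-free cocompact lattice. Then $H^1(\Gamma,L^p(\Omega,\nu))=0$ for every measure-preserving action of $\Gamma$.*

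*Proof.* Let $b$ be a cocycle. By Lemma 2.1 we may assume that $L^2(\Omega,\nu)$ has no nonzero invariant vector. Let $u$ be given by Proposition 4.2. We show that $\rho=0$ almost everywhere.

By (5.1) with $\phi=1$,
$$\int_Z\rho^p(a_0D_0+a_1D_1+a_2D_2)=0.$$
The integrand is nonnegative by Proposition 3.3. So for almost every $\omega$, equality holds in that proposition throughout the open set $\{\rho(\cdot,\omega)>0\}$.

On this set $Y_2=\beta e-v$ vanishes identically. Hence so does $D_2=\rho^{-p}\operatorname{div}(\rho^pY_2)$. On the other hand, the equality conditions and (3.7) give $D_2=4k(1-|y|^2)$. Therefore
$$|y|=|z|=1\quad\text{wherever }\rho>0.$$

In case (II) we also have $y=0$ wherever $\rho>0$. So $\rho=0$ almost everywhere.

In case (I) we have $p=m+2k$. Then (3.6) and (3.7) give $D_0=r_3\ge0$ and $\langle He,Y_0\rangle=1$ on $\{\rho>0\}$. Apply (5.1) with $i=0$ and $\phi(t)=t/(1+t)$:
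$$0\ge\int_Z\frac{\rho^{p+1}}{(1+\rho)^2}.$$
Again $\rho=0$ almost everywhere.

Thus $u(x,\omega)=h(\omega)$ for some $h\in L^p(\Omega)$. Proposition 4.2(2) now says $b(\gamma)=h-h\circ\gamma^{-1}$. ∎

## 6. Growth of cocycles: proof of Theorem D

For $p\le2$, all $L^p$-cocycles of a Kazhdan group are bounded [BFGM, BGM]. So let $p>2$. By Lemma 2.1, after discarding a bounded component of $b$, we may assume that $\lambda$ has no nonzero invariant vector.

As in [NP], we follow the cocycle along a random walk. Let $s_1,s_2,\dots$ be independent with law $\mu$, and put $g_j=s_1\cdots s_j$, with $g_0=1$.

**Lemma 6.1.** $\ \mathbb E\max_{j\le N}\|b(g_j)\|_p^p\le CN$.

*Proof.* We have $b(g_j)=\sum_{i\le j}\pi(g_{i-1})b(s_i)$. Put
$$F_i=|\pi(g_{i-1})b(s_i)|^{p/2}=\lambda(g_{i-1})|b(s_i)|^{p/2}.$$
These functions are uniformly bounded in $L^2$. For $i<j$, independence gives
$$\mathbb E\langle F_i,F_j\rangle=\Big\langle\mathbb E\big[\lambda(s_i^{-1})|b(s_i)|^{p/2}\big],\ \lambda(\mu)^{j-i-1}\,\mathbb E\big[|b(s_j)|^{p/2}\big]\Big\rangle\le C\kappa^{j-i}.$$
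The same upper bound holds for $i=j$.

Fix an integer $l\ge p$. By subadditivity of $t\mapsto t^{p/l}$, for every $j\le N$ we have pointwise
$$|b(g_j)|^p\le\Big(\sum_{i\le N}F_i^{2/l}\Big)^l\le l!\sum_{i_1\le\dots\le i_l\le N}F_{i_1}^{2/l}\cdots F_{i_l}^{2/l}.$$
By Hölder's inequality, the expected integral of one product is at most
$$C\big(\mathbb E\langle F_{i_1},F_{i_l}\rangle\big)^{2/l}\le C\kappa^{2(i_l-i_1)/l}.$$
There are at most $N(d+1)^{l-2}$ terms with $i_l-i_1=d$. Summing over $d$ proves the lemma. ∎

*Proof of Theorem D(1).* Since $\Lambda$ is noncompact, its regular representation $\sigma$ has no nonzero invariant vector. For a ball $B$ in the word metric,
$$\operatorname{vol}(S)\,\mathbb P(g_N\in B)\le\langle\sigma(\mu)^N1_S,1_{BS}\rangle\le C\kappa^N\operatorname{vol}(BS)^{1/2}.$$
Balls grow at most exponentially. So for some $\epsilon>0$,
$$\mathbb P(|g_N|\le\epsilon N)\to0.\tag{6.1}$$
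Together with Lemma 6.1 and Markov's inequality, this gives, for each large $N$, an element $g$ with $|g|>\epsilon N$ and $\|b(g)\|^p\le CN$. Hence the compression of $b$ is at most $1/p$. ∎

*Proof of Theorem D(2).* Take $\Lambda=G$. Changing the origin of $L^p$ changes $b$ by a bounded amount.

If the origin is $K$-fixed, then $\|b\|$ is bi-$K$-invariant. Since $G$ has rank one, $\|b(g)\|=\psi(d(o,go))$ for a function $\psi$. The cocycle identity along a one-parameter group of transvections gives $|\psi(s)-\psi(t)|\le C(1+|s-t|)$. We must show that $\psi(t)\asymp t^{1/p}$ for large $t$.

By Lemma 2.2, $1-\pi(\mu)$ is invertible. We may therefore move the origin so that $\int b\,d\mu=0$. We still have $\|b(g)\|=\psi(d(o,go))+O(1)$.

Let $T$ be the first time $j$ at which $d(o,g_jo)\ge t$. The steps are bounded, so
$$T\ge ct,\qquad\|b(g_T)\|=\psi(t)+O(1).$$
By (6.1), $T$ is finite almost surely, and $\mathbb P(T\le Ct)\ge\frac12$ for large $t$. Lemma 6.1 then gives $\psi(t)\le Ct^{1/p}$.

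For the lower bound, use the scalar inequality
$$|a+a'|^p\ge|a|^p+p|a|^{p-2}aa'+c_p|a'|^p,\qquad c_p>0.$$
Since $b(g_j)$ is a martingale, it shows that $\|b(g_j)\|^p-\delta j$ is a submartingale, where $\delta=c_p\int\|b\|^p\,d\mu$. Here $\delta>0$ because the action has no fixed point.

For fixed $t$, the norms $\|b(g_j)\|$ with $j\le T$ are uniformly bounded. Optional stopping therefore gives
$$\mathbb E\|b(g_T)\|^p\ge\delta\,\mathbb ET\ge c\delta t.$$
So $\psi(t)\ge ct^{1/p}-C$. ∎

## 7. Proofs of Theorems A and B and of Corollary C

**Theorem A(3).** We use the horizontal derivative of the Busemann cocycle. Related cocycles, for uniformly bounded Hilbert space representations, appear in work of Julg and Nishikawa; see [Ni].

We recall some standard boundary geometry [Pa2]. For $x\in X$, identify $\partial X$ with the unit sphere of $T_xX$. The subspaces $W$ of §3.1 form a bracket-generating distribution on $\partial X$, called horizontal, which does not depend on $x$. Let $|\cdot|_x$ be the round metric on this distribution, and let $\nu_x$ be the round probability measure on $\partial X$. With $B_\xi(x,o)=\lim_{x'\to\xi}\big(d(x,x')-d(o,x')\big)$, one has
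$$|\cdot|_x=e^{-B_\xi(x,o)}|\cdot|_o,\qquad d\nu_x(\xi)=e^{-QB_\xi(x,o)}\,d\nu_o(\xi).\tag{7.1}$$

Let $\Omega$ be the space of pairs $(\xi,[w])$, where $[w]$ is a ray of horizontal vectors at $\xi\in\partial X$. Give it the measure obtained from $\nu_o$ and the round probability measures on the fibres. The group $K$ acts transitively on $\Omega$. Let $\pi$ be the isometric representation on $L^Q(\Omega)$ given by the action of $G$, without signs.

A horizontal 1-form $\vartheta$ determines the function $\vartheta(w)/|w|_o$ on $\Omega$. By (7.1), this correspondence intertwines the action of $G$ on forms with $\pi$. Hence
$$b(g)(\xi,[w])=\frac{\big(d_\xi B_\xi(go,o)\big)(w)}{|w|_o}$$
is a continuous cocycle for $\pi$. It vanishes on $K$ and is odd under $w\mapsto-w$. It is nonzero, because the distribution is bracket-generating and $\xi\mapsto B_\xi(go,o)$ is nonconstant when $go\ne o$.

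A fixed point $f$ would be $\pi(K)$-invariant, hence constant. Then $b(g)=f-\pi(g)f$ would be even in $w$, a contradiction. So this action on $L^Q$ has no fixed point, and $b$ is unbounded.

By (MS1), $G$ also has an unbounded action on an $L^p$-space for each $p>Q$. All these actions are proper by Theorem D(2), and so are their restrictions to lattices. ∎

**Theorem A(1) and A(2).** Let $r<Q$ in case (1), and $r<p_n$ in case (2). Choose an admissible $p>r$. By (MS1) and Theorem 5.2, every $L^r$-cocycle of a torsion-free cocompact lattice is bounded.

Such a lattice is cocompact in $G$, and every cocompact lattice contains one with finite index. So $G$ and its cocompact lattices have $FL^r$. For the other lattices, apply (MS2). The converse in (1) follows from (3).

For the numerical estimate, $(n-1)(n+8)\ge(n+2)^2$ when $n\ge4$. Hence
$$p_n\ge\frac{(22+4\sqrt{10})\,n+8\sqrt{10}-4}{9}>3.84\,n+2.\qquad∎$$

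**Theorem B.** By Theorem 5.2, a cocycle with values in $L^Q(\Omega,\nu)$ is bounded on a torsion-free subgroup of finite index. It is then bounded on $\Gamma$, hence a coboundary.

A linear isometry of $\ell^Q(I)$ is a signed permutation. So an isometric representation on $\ell^Q(I)$ embeds, up to a scalar factor, as the odd functions in a permutation representation on $\ell^Q(I\times\{\pm1\})$. Its cocycles are therefore bounded.

The case $p<Q$ is contained in Theorem A. For $p>Q$, the group $\Gamma$ acts properly on $\ell^p$ by [Bo2]. ∎

**Corollary C.** The group $\Gamma'$ contains an infinite Kazhdan group, so it is non-elementary. By [Bo2], it acts properly on $\ell^p$ for every $p$ above the Ahlfors regular conformal dimension of $\partial\Gamma'$. The resulting action of the lattice has unbounded orbits. Theorem A forces $p\ge Q$ in case (1) and $p\ge p_n$ in case (2). ∎
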